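\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Om}{\Omega}
\newcommand{\Omb}{\overline{\Omega}}
\newcommand{\hs}{{\mathcal H}}
\newcommand{\hn}{\hs^{N-1}}
\newcommand{\Es}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\tsub}{\,\tilde{\subseteq}\,}
\newcommand{\sm}{\setminus}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\step}[1]{\par\vskip8pt\noindent{\bf #1}}

\title[Stability of unilateral minimality in linearized elasticity]
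{Stability of unilateral minimality properties in linearized elasticity and crack growth in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the unilateral minimality properties of linearized elasticity are stable under $\Gamma$-convergence of the energies and $\sigma$-convergence of the cracks, in every dimension and with no topological restriction on the cracks. The main tool is an inequality which replaces the coarea formula when only the symmetrized gradient is controlled. As applications we obtain the existence and the homogenization of quasistatic crack evolutions in three-dimensional linearized elasticity.
\end{abstract}
\maketitle

\section*{Introduction}

The subject of this paper is the behavior of the {\it unilateral minimality properties} of linearized elasticity when both the crack and the material vary, together with its consequences for crack growth in bodies of arbitrary dimension.

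Let $\Om\subseteq\R^N$, $N\ge2$, be the reference configuration of a brittle body, let $K$ be a crack, and let $u:\Om\to\R^N$ be a displacement which may jump only across $K$. Denoting by $e(u)$ the symmetric part of $\nabla u$ and by $\nu$ the normal to $K$, the energy of this configuration is
\begin{equation}\label{totener}
\Es(u,K):=\int_\Om f(x,e(u))\,dx+\int_K g(x,\nu)\,d\hn .
\end{equation}
The pair $(u,K)$ is a {\it unilateral minimizer} if $\Es(u,K)\le\Es(v,H)$ for every crack $H$ containing $K$ and every displacement $v$ which jumps only across $H$ and has the prescribed boundary values.

This is the equilibrium condition in the model of Francfort and Marigo \cite{FM}, where it is coupled with irreversibility and with an energy balance. Whether one constructs an evolution by time discretization or homogenizes a composite, one meets a problem of {\it stability}. Given unilateral minimizers $(u_n,K_n)$ for densities $f_n,g_n$, one has to find a limit crack and limit densities for which the limit displacement is still a unilateral minimizer.

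For energies which control the full gradient the problem is well understood. Dal Maso and Toader \cite{DMT} solved it for planar cracks with a bounded number of connected components. Francfort and Larsen \cite{FL} removed both restrictions by their Transfer of Jump Sets, and Dal Maso, Francfort and Toader \cite{DMFT} treated finite elasticity. Varying densities were considered by Giacomini and Ponsiglione \cite{GP}. They introduced the {\it $\sigma$-convergence} of rectifiable sets and proved, for scalar $u$, that stability holds with $K$ the $\sigma$-limit of $(K_n)$ and with $f$ and $g$ computed separately from $(f_n)$ and $(g_n)$. The separation of bulk and surface effects in the $\Gamma$-limit was extended to vector valued maps in \cite{CDSZ}.

For the energy \eqref{totener} the available results are, to our knowledge, confined to the plane. Chambolle \cite{Ch} dealt with cracks having a bounded number of components. Friedrich and Solombrino \cite{FS} proved stability and existence of evolutions for arbitrary cracks, with $N=2$, a fixed quadratic $f$ and $g\equiv1$; see also \cite{CFS}, where $\sigma$-convergence is used for a planar finite element scheme. Friedrich, Perugini and Solombrino \cite{FPS} identified the bulk part of the $\Gamma$-limit of varying energies in every dimension, but the surface part only when $N=2$ and the growth exponent is $p\ge2$, or when $g_n$ is a fixed continuous density. Both \cite{FS} and \cite{FPS} rely on Friedrich's planar piecewise Korn inequality \cite{F}, and both leave the higher dimensional case open.

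Our main result (Theorem \ref{stabilitythm}) is that the stability theorem of \cite{GP} holds in linearized elasticity for every $N\ge2$ and every $p>1$, with Carath\'eodory densities $f_n$, Borel densities $g_n$, and an arbitrary Dirichlet part of the boundary. The displacements are not assumed to be bounded or to converge, so that fragments of the body may escape to infinity.

The difficulty is to show that the limit displacement jumps only across the $\sigma$-limit $K$. Near a jump point one needs sets which separate the two sides and whose boundaries lie almost entirely in $K_n$. In the scalar case level sets of $u_n$ do this, by the coarea formula, which is of no use if only $e(u_n)$ is controlled. We do not prove a piecewise Korn inequality. We show instead (Theorem \ref{separation}) that for $u\in GSBD^p(B_2)$ and $0<\lambda_1<\lambda_2$ there is a set $E\subseteq B_1\cap\{|u|\le\lambda_2\}$ such that
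$$
\hn\big((\partial^*E\cap B_1)\sm J_u\big)+\big|(B_1\cap\{|u|<\lambda_1\})\sm E\big|
\le \frac{C}{\log(\lambda_2/\lambda_1)}\Big(1+\hn(J_u)+\lambda_1^{-p}\int_{B_2}|e(u)|^p\,dx\Big).
$$
Here $J_u$ is the jump set of $u$, and it is not required to be small. The idea is that, along a line of direction $\xi$, the component $u\cdot\xi$ is almost constant until the line meets the crack. A region where $|u|$ is of order $\lambda$ can therefore see only the part of the crack where a trace of $u\cdot\xi$ is of order $\lambda$, and this part is small for most orders of magnitude. For such a $\lambda$ we obtain local rigidity, however large the rest of the crack is. The set $E$ is then defined through a maximal function, and not as a level set of $|u|$.

Two applications follow. Bulk and surface energies of the form \eqref{totener} do not interact in the $\Gamma$-limit, for all $N\ge2$ and $p>1$ (Theorem \ref{gammaresult}). For quadratic bulk energies, quasistatic evolutions exist in every dimension (Corollary \ref{existence}), and evolutions in composite materials converge to evolutions of the effective material (Theorem \ref{compevol}).

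The plan is as follows. Section \ref{prel} fixes the setting and states the results taken from the literature. The inequality above is proved in Section \ref{coareasec}, and it is applied to $\sigma$-convergence in Section \ref{sigmasec}. Section \ref{gammasec} contains the Transfer of Jump Sets and the $\Gamma$-convergence result. Stability is proved in Section \ref{stabilitysec}, and evolutions are studied in Section \ref{evolsec}.

\section{Functional setting and known results}\label{prel}

Throughout, $N\ge2$ and $1<p<+\infty$. We write $B_r:=B_r(0)$, and $K\tsub H$ if $\hn(K\sm H)=0$. For a measurable set $E$, we denote by $E^{(1)}$ the set of its points of density one and by $\partial^*E$ its essential boundary in $\R^N$. If $E$ has finite perimeter, $\nu_E$ is its inner normal. A {\it rigid motion} is an affine map $a:\R^N\to\R^N$ with $e(a)=0$.

We refer to \cite{AFP} for $BV$ functions and rectifiable sets. We shall often use two consequences of \cite[Theorem 2.56]{AFP}. If $\mu$ is a finite measure, then $\mu(\overline B_r(x))=O(r^{N-1})$ as $r\to0$ for $\hn$-a.e.\ $x$. If $\Sigma$ is a Borel set with $\hn(\Sigma)<+\infty$, then $\hn(\Sigma\cap B_r(x))=o(r^{N-1})$ for $\hn$-a.e.\ $x\notin\Sigma$.

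We also need the usual way of pasting two sets $E,F$ of finite perimeter in $B=B_r(x)$. Given $0<\eps<1$, by Fubini's theorem there is $r'\in((1-\eps)r,r)$ such that the set $E'$ equal to $E$ in $B_{r'}(x)$ and to $F$ elsewhere satisfies
\begin{equation}\label{paste}
\partial^*E'\cap B\tsub \partial^*E\cup\big(\partial^*F\sm B_{(1-\eps)r}(x)\big)\cup\Sigma',
\qquad \hn(\Sigma')\le\frac{|(E\triangle F)\cap B|}{\eps r}.
\end{equation}

\subsection*{Displacements}
For $A\subseteq\R^N$ open and bounded, $GSBD^p(A)$ is the space of generalized special functions of bounded deformation of Dal Maso \cite{DM} with $e(u)\in L^p(A)$ and $\hn(J_u)<+\infty$. It is a vector space, it contains $W^{1,p}(A;\R^N)$ and the piecewise rigid motions on Caccioppoli partitions, and it is stable under gluing along sets of finite perimeter. The set $J_u$ is rectifiable, $u$ has one-sided approximate limits $u^\pm$ at $\hn$-a.e.\ point of any rectifiable subset of $A$, and $e(u)=e(v)$ a.e.\ on $\{u=v\}$. In the next three theorems $A$ is a bounded connected open set with Lipschitz boundary.

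\begin{theorem}[{\cite[Theorem 1.1]{CC1}}]\label{density}
For every $u\in GSBD^p(A)$ there are $u_k\in SBV^p(A;\R^N)\cap L^\infty(A;\R^N)$, with $J_{u_k}$ closed in $A$ and $u_k\in W^{1,\infty}(A\sm J_{u_k};\R^N)$, such that $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^p(A)$ and $\hn(J_{u_k}\triangle J_u)\to0$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.2 and 4.1]{CCS}}]\label{korn}
There is $c=c(N,p,A)$, invariant under dilations and isometries of $A$, with the following property. For every $u\in GSBD^p(A)$ there are a set $\omega\subseteq A$ of finite perimeter and $z\in W^{1,p}(A;\R^N)$ such that $z=u$ on $A\sm\omega$ and
$$
\hn(\partial^*\omega)\le c\,\hn(J_u),\qquad \int_A|e(z)|^p\,dx\le c\int_A|e(u)|^p\,dx .
$$
\end{theorem}

By the isoperimetric inequality we also have $|\omega|\le C\,\hn(J_u)^{N/(N-1)}$.

\begin{theorem}[{\cite[Theorem 1.1]{CC2}}]\label{compactness}
Let $u_n\in GSBD^p(A)$ satisfy $\|e(u_n)\|_{L^p}+\hn(J_{u_n})\le C$. Up to a subsequence there are a Caccioppoli partition $(P_j)$ of $A$, rigid motions $a_n^j$ and $u\in GSBD^p(A)$ such that $|a_n^i-a_n^j|\to+\infty$ a.e.\ for $i\ne j$, $u_n-a_n^j\to u$ a.e.\ in $P_j$, and $e(u_n)\weak e(u)$ weakly in $L^p(A)$.
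\end{theorem}

\subsection*{Cracks and boundary conditions}
Let $\Om$ be a bounded open set with Lipschitz boundary, and let $\Om'$ be an open ball containing $\Omb$. A {\it crack} is a rectifiable set $K\subseteq\Omb$ with $\hn(K)<+\infty$. We fix a Borel set $S\subseteq\Omb$ with $\hn(S)<+\infty$, across which displacements may jump at no cost. For $\psi\in W^{1,p}(\Om';\R^N)$ the admissible displacements are
$$
AD(\psi,K):=\{u\in GSBD^p(\Om')\,:\,u=\psi\text{ on }\Om'\sm\Omb,\ J_u\tsub K\cup S\}.
$$
The choice $S=\partial\Om\sm\partial_D\Om$ imposes $u=\psi$ on $\partial_D\Om\sm K$ in the sense of traces, and $S=\partial\Om$ imposes no boundary condition. A preexisting crack can also be included in $S$.

\subsection*{Energies}
Let $0<\alpha\le\beta$ and let $a_0\in L^1(\Om)$ be nonnegative. We consider nonnegative Carath\'eodory functions $f_n$ on $\Om\times\R^{N\times N}_{\rm sym}$ and Borel functions $g_n$ on $\Omb\times S^{N-1}$, even in $\nu$, such that
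\begin{equation}\label{growth}
\alpha|\xi|^p-a_0(x)\le f_n(x,\xi)\le a_0(x)+\beta|\xi|^p,\qquad \alpha\le g_n(x,\nu)\le\beta .
\end{equation}
As in \cite[Section 7]{GP}, we set $g_n:=\beta+1$ on $(\Om'\sm\Omb)\times S^{N-1}$. The {\it effective densities} $f$ and $g$ are defined by the following assumptions, which are in force from Section \ref{gammasec} on.
\begin{itemize}
\item[(F)] For every open $A\subseteq\Om$ the functionals $\int_Af_n(x,e(w))\,dx$ on $W^{1,p}(A;\R^N)$ $\Gamma$-converge in $L^p$ to $\int_Af(x,e(w))\,dx$, where $f\ge0$ is a Carath\'eodory function satisfying \eqref{growth}.
\item[(G)] For every open $A\subseteq\Om'$ the functionals $\int_{\partial^*E\cap A}g_n(x,\nu_E)\,d\hn$ on sets of finite perimeter $\Gamma$-converge in $L^1$ to $\int_{\partial^*E\cap A}g(x,\nu_E)\,d\hn$, where $g$ is a Borel function with $\alpha\le g\le\beta+1$.
\end{itemize}
Both assumptions always hold along a subsequence: see \cite[Chapter 20]{dm} and \cite{FPS} for (F), and \cite{AB} and \cite[Proposition 3.2]{GP} for (G). By De Giorgi's cut-off argument \cite[Chapters 18--21]{dm}, when $A$ is a ball the recovery sequences in (F) can be chosen in $w+W^{1,p}_0(A;\R^N)$.

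\subsection*{Convergence of cracks}
For cracks $K_n$, sets $E$ of finite perimeter and open sets $A\subseteq\Om'$, let
$$
\hs_n^-(E,A):=\hn\big((\partial^*E\cap A)\sm K_n\big).
$$

\begin{definition}[{\cite[Definitions 5.1 and 5.10]{GP}}]\label{sigmadef}
The cracks $K_n$ {\it $\sigma$-converge} to $K$ if, for every $A$, $\hs_n^-(\cdot,A)$ $\Gamma$-converges in $L^1$ to a functional $\hs^-(E,A)=\int_{\partial^*E\cap A}h^-(x,\nu_E)\,d\hn$, and $K$ is the largest rectifiable set, with respect to $\tsub$, such that $h^-(x,\nu_K(x))=0$ for $\hn$-a.e.\ $x\in K$.
\end{definition}

Since $\hs^-(E,A)\le\hn(\partial^*E\cap A)$ for every $A$, the definition gives
\begin{equation}\label{hminus}
\hs^-(E,A)\le\hn\big((\partial^*E\cap A)\sm K\big).
\end{equation}
The constant sequence $K_n=\emptyset$ $\sigma$-converges to $\emptyset$.

\begin{proposition}[{\cite[Propositions 5.3 and 5.6]{GP}}]\label{sigmaprop}
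A sequence of cracks with $\hn(K_n)\le C$ has a subsequence which $\sigma$-converges to a crack. If $K_n$ $\sigma$-converges to $K$ and {\rm(G)} holds, then
$$
\int_Kg(x,\nu)\,d\hn\le\liminf_{n\to+\infty}\int_{K_n}g_n(x,\nu)\,d\hn .
$$
\end{proposition}

\section{A substitute for the coarea formula}\label{coareasec}

This section is devoted to the following result.

\begin{theorem}\label{separation}
There is $C=C(N,p)$ such that for every $u\in GSBD^p(B_2)$ and all $0<\lambda_1<\lambda_2$ there exists a set $E\subseteq B_1$ of finite perimeter, with $|u|\le\lambda_2$ a.e.\ on $E$, satisfying
\begin{multline}\label{sepineq}
\hn\big((\partial^*E\cap B_1)\sm J_u\big)+\big|(B_1\cap\{|u|<\lambda_1\})\sm E\big|\\
\le\frac{C}{\log(\lambda_2/\lambda_1)}\Big(1+\hn(J_u)+\lambda_1^{-p}\int_{B_2}|e(u)|^p\,dx\Big).
\end{multline}
\end{theorem}

We call $u$ {\it regular} if $u\in SBV^p(B_2;\R^N)$, $J_u$ is closed in $B_2$, and $u$ is locally Lipschitz on $B_2\sm J_u$. For such $u$, for $\Lambda>1$ and $\xi\in S^{N-1}$, let
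$$
J^\xi:=\{y\in J_u\,:\,|u^+(y)\cdot\xi|\in[1/\Lambda,\Lambda]\ \text{ or }\ |u^-(y)\cdot\xi|\in[1/\Lambda,\Lambda]\},
$$
and define a finite measure on $B_2$ by
\begin{equation}\label{defmu}
\mu_u(A):=\int_A|e(u)|^p\,dx+\big|A\cap\{1/\Lambda\le|u|\le\Lambda\}\big|+\int_{S^{N-1}}\hn(A\cap J^\xi)\,d\hn(\xi).
\end{equation}
We set $\gamma:=1-1/p>0$.

The first lemma is a rigidity statement. Recovering a rigid motion from segments issuing from the vertices of a simplex is an idea of Chambolle, Conti and Francfort \cite{CCF}, who assume that the whole jump set is small. Here only the part of it which is measured by $\mu_u$ has to be small.

\begin{lemma}\label{rigidity}
Let $\theta,\kappa\in(0,1)$ and $L>1$. There are $\Lambda\ge L+1$ and $\eta>0$, depending only on $N,p,\theta,\kappa,L$, with the following property. Let $u$ be regular and let $B\subseteq B_2$ be a ball of radius $r\le1$ such that
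$$
\mu_u(B)\le\eta r^{N-1}\qquad\text{and}\qquad |B\cap\{1/L\le|u|\le L\}|\ge\theta|B| .
$$
Then there is a rigid motion $a$ such that
\begin{equation}\label{rigid}
|B\cap\{|u-a|>\kappa r^\gamma\}|\le\theta|B| .
\end{equation}
\end{lemma}

\begin{proof}
Let $Z:=(B\sm J_u)\cap\{1/L\le|u|\le L\}$. The constants $\Lambda\ge L+1$, $\kappa'\in(0,1/\Lambda]$ and $\eta$ will be chosen at the end. We say that a pair $(z,y)\in Z\times B$ is {\it good} if the segment $[z,y]$ does not meet $J_u$ and
\begin{equation}\label{goodpair}
|(u(y)-u(z))\cdot(y-z)|\le2\kappa'r^{1+\gamma}.
\end{equation}

\step{Step 1: Most pairs are good.}
Write $\xi:=(y-z)/|y-z|$, and consider the following subsets of $Z\times B$:
\begin{gather*}
X_1:=\{|u(z)\cdot\xi|<2/\Lambda\},\qquad X_2:=\Big\{\int_{[z,y]}|e(u)|\,d\hs^1>\kappa'r^\gamma\Big\},\\
X_3:=\{(z+\R\xi)\cap B\cap J^\xi\neq\emptyset\}.
\end{gather*}
We claim that a.e.\ pair outside $X_1\cup X_2\cup X_3$ is good. By the slicing theory of $BV$ functions \cite[Theorem 3.108]{AFP}, for a.e.\ pair the function $s\mapsto u(z+s\xi)\cdot\xi$ has derivative $e(u)\xi\cdot\xi$ a.e., and at each point of $J_u$ its one-sided limits are $u^\pm\cdot\xi$. Suppose that $[z,y]$ meets $J_u$, and let $w$ be the first point of intersection, which exists because $J_u$ is closed. As $(z,y)\notin X_2$, on $[z,w)$ the function $u\cdot\xi$ differs from $u(z)\cdot\xi$ by at most $\kappa'\le1/\Lambda$. As $(z,y)\notin X_1$, its limit at $w$ has modulus in $[1/\Lambda,\Lambda]$. Thus $w\in J^\xi$, contrary to $(z,y)\notin X_3$. So the segment does not meet $J_u$, and integration along it gives \eqref{goodpair}.

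Let us estimate the three sets, with constants depending only on $N$ and $p$. Since $|u(z)|\ge1/L$, the directions with $|u(z)\cdot\xi|<2/\Lambda$ have measure at most $CL/\Lambda$. Hence $|X_1|\le C(L/\Lambda)|B|^2$. By Fubini's theorem and H\"older's inequality,
$$
\int_B\int_B\int_{[z,y]}|e(u)|\,d\hs^1\,dy\,dz\le Cr^{N+1}\int_B|e(u)|\,dx\le C\eta^{1/p}r^{2N+\gamma},
$$
so that $|X_2|\le C(\eta^{1/p}/\kappa')|B|^2$. Finally, for fixed $\xi$, the points $z\in B$ whose line in direction $\xi$ meets $B\cap J^\xi$ form a set of measure at most $2r\,\hn(B\cap J^\xi)$. Writing $y$ in polar coordinates about $z$ we get $|X_3|\le Cr^{N+1}\mu_u(B)\le C\eta|B|^2$. The pairs which are not good thus have measure at most $\tau|B|^2$, where
$$
\tau:=C\big(L/\Lambda+\eta^{1/p}/\kappa'+\eta\big).
$$

\step{Step 2: Choice of a simplex.}
We look for $z_0,\dots,z_N\in Z$ such that
\begin{itemize}
\item[(a)] $|\det(z_1-z_0,\dots,z_N-z_0)|\ge d\,r^N$;
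\item[(b)] $(z_i,z_j)$ is good for $i\ne j$;
\item[(c)] for each $i$, the points $y\in B$ for which $(z_i,y)$ is not good have measure at most $\theta|B|/(N+1)$.
\end{itemize}
We have $|Z^{N+1}|\ge\theta^{N+1}|B|^{N+1}$. For a small $d=d(N,\theta)>0$, the tuples violating (a) have measure at most $\frac12\theta^{N+1}|B|^{N+1}$. Those violating (b) or (c) have measure at most $2(N+1)^2(\tau/\theta)|B|^{N+1}$. The required points therefore exist as soon as
\begin{equation}\label{tausmall}
4(N+1)^2\tau<\theta^{N+2}.
\end{equation}

\step{Step 3: The rigid motion.}
In this step $C'$ denotes constants depending only on $N$ and $d$. Let $M+W$, with $M$ symmetric and $W$ skew, be the gradient of the affine map which agrees with $u$ at $z_0,\dots,z_N$. By (b), $|M(z_i-z_j)\cdot(z_i-z_j)|\le2\kappa'r^{1+\gamma}$ for all $i,j$. By polarization and (a), $|M|\le C'\kappa'r^{\gamma-1}$. Hence $a(y):=u(z_0)+W(y-z_0)$ satisfies $|u(z_i)-a(z_i)|\le C'\kappa'r^\gamma$ for every $i$.

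By (c), outside a set of measure at most $\theta|B|$ the point $y$ forms a good pair with every $z_i$. Since $(a(y)-a(z_i))\cdot(y-z_i)=0$, for such $y$ we obtain
$$
|(u(y)-a(y))\cdot(y-z_i)|\le C'\kappa'r^{1+\gamma},\qquad i=0,\dots,N.
$$
Subtracting the relation for $i=0$ from the others and using (a), we get $|u(y)-a(y)|\le C'\kappa'r^\gamma$.

To conclude we choose first $\Lambda$ large, then $\kappa'\le\min\{1/\Lambda,\kappa/C'\}$, and finally $\eta$ small, so that \eqref{tausmall} holds.
\end{proof}

For an affine map $a:\R^N\to\R^N$ and a ball $B$ of radius $r$, let $\|a\|_B:=\sup_B|a|$, and let $2B$ be the concentric ball of radius $2r$. We need three elementary facts.
\begin{itemize}
\item[(A1)] $\|a\|_{2B}\le2\|a\|_B$.
\item[(A2)] $|a|\ge\frac34\|a\|_B$ on a subset of $B$ of measure at least $8^{-N}|B|$.
\item[(A3)] If $|a|\le s$ on a subset of $B$ of measure at least $\theta|B|$, then $\|a\|_B\le C_1s$, where $C_1=C_1(N,\theta)\ge1$.
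\end{itemize}
The first two hold because the Lipschitz constant of $a$ is at most $\|a\|_B/r$, and because the points of $B$ within distance $r/4$ of a maximum point of $|a|$ contain a ball of radius $r/8$. The third follows by estimating the volume of the slab $\{|a\cdot\zeta|\le s\}$, where $\zeta$ is a unit vector with $\sup_B|a\cdot\zeta|=\|a\|_B$.

\begin{proposition}\label{onelevel}
There are $\Lambda>1$ and $C$, depending only on $N$ and $p$, such that for every regular $u$ there is a set $E\subseteq B_1\cap\{|u|<1\}$ of finite perimeter with
$$
\hn\big((\partial^*E\cap B_1)\sm J_u\big)+\big|(B_1\cap\{|u|<1\})\sm E\big|\le C\mu_u(B_2).
$$
\end{proposition}

\begin{proof}
We fix the constants
$$
c:=\tfrac12\,8^{-N},\qquad \theta:=2^{-N-1}c,\qquad L:=8C_1+2,\qquad \kappa:=\frac{1-2^{-\gamma}}{16\,C_1},
$$
where $C_1=C_1(N,\theta)$ is given by (A3). Note that $\kappa\le1/16$. Let $\Lambda$ and $\eta$ be given by Lemma \ref{rigidity}, with $\eta$ decreased so that $\eta\le c|B_1|/2$.

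Let $\varphi:[0,+\infty)\to[0,1]$ be continuous, equal to $1$ on $[1,6]$ and to $0$ outside $[1/2,7]$. For $x\in B_1$ set
$$
\Phi(x):=\sup_{0<r\le1}\frac1{|B_r|}\int_{B_r(x)}\varphi(|u|)\,dy .
$$
These averages extend to a continuous function of $(x,r)\in(B_1\sm J_u)\times[0,1]$, with value $\varphi(|u(x)|)$ at $r=0$. So $\Phi$ is continuous on $B_1\sm J_u$, and $\Phi\ge\varphi(|u|)$ there. Let also
$$
D:=\{x\in B_1\,:\,\mu_u(B_r(x))>\eta r^{N-1}\text{ for some }r\in(0,1]\}.
$$

\step{Step 1: Rigid balls.}
We call a ball $B\subseteq B_2$ of radius $r\le1$ {\it rigid, with motion $a$,} if \eqref{rigid} holds. Let $B$ be such a ball, and let $B'$ be either $B$ or the concentric ball of half the radius. Since $8^{-N}-2^N\theta>c$, (A2) gives
\begin{equation}\label{values}
\tfrac34\|a\|_{B'}-\kappa\le|u|\le\|a\|_{B'}+\kappa\quad\text{on a subset of $B'$ of measure greater than }c|B'| .
\end{equation}
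If $B=2B'$ and $B'$ is also rigid, with motion $a'$, then $|a-a'|\le2\kappa r^\gamma$ on at least half of $B'$. By (A3),
\begin{equation}\label{drift}
\|a-a'\|_{B'}\le2C_1\kappa\,r^\gamma .
\end{equation}
By the choice of $\kappa$, the right-hand sides of \eqref{drift} add up to at most $1/8$ along any geometric progression of ratio $2$ of radii $r\le1$. This is where $p>1$ is used.

\step{Step 2: A gap for $\Phi$.}
We claim that
\begin{equation}\label{gap}
x\in B_1\sm(J_u\cup D)\ \text{ and }\ |u(x)|\le1\quad\Longrightarrow\quad\Phi(x)\ne c .
\end{equation}
Suppose that $\Phi(x)=c$. It is enough to find a rigid ball $B$ centered at $x$ whose motion satisfies $2\le\|a\|_B\le5$. Indeed \eqref{values} then gives $1\le|u|\le6$ on a fraction of $B$ greater than $c$, so that $\Phi(x)>c$.

There is a ball $B^0=B_{r_0}(x)$, $r_0\le1$, on a fraction at least $c/2$ of which $1/2\le|u|\le7$. Since $x\notin D$, Lemma \ref{rigidity} shows that $B^0$ is rigid, with a motion $a^0$. On a fraction at least $c/2-\theta\ge\theta$ of $B^0$ we have $1/2-\kappa\le|a^0|\le7+\kappa$. Hence $s_0:=\|a^0\|_{B^0}$ satisfies
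$$
7/16\le s_0\le8C_1 .
$$
If $s_0\in[2,5]$ we are done. Otherwise we construct rigid balls $B^k=B_{r_k}(x)$ with motions $a^k$, and we write $s_k:=\|a^k\|_{B^k}$.

{\it Case $s_0<2$.} Let $r_k:=2^kr_0$. Assume that $B^0,\dots,B^k$ are rigid and that $s_0,\dots,s_k<2$. By \eqref{drift}, $s_{j+1}\ge s_j-2C_1\kappa r_{j+1}^\gamma$ for $j<k$, so that $s_k\ge7/16-1/8>1/4$. By \eqref{values}, $1/8\le|u|\le3$ on a subset of $B^k$ of measure greater than $c|B^k|$. The second term in \eqref{defmu} then gives $c|B_1|r_k^N<\mu_u(B^k)\le\eta r_k^{N-1}$, that is, $r_k<1/2$. Thus $r_{k+1}<1$, and the same subset fills a fraction at least $2^{-N}c\ge\theta$ of $B^{k+1}$. By Lemma \ref{rigidity}, $B^{k+1}$ is rigid. By (A1) and \eqref{drift}, $s_{k+1}\le2(s_k+1/8)<5$. Since the radii double and stay below $1$, after finitely many steps we reach $s_{k+1}\in[2,5)$.

{\it Case $s_0>5$.} Let $r_k:=2^{-k}r_0$. Assume that $B^0,\dots,B^k$ are rigid and that $s_0,\dots,s_k>5$. By \eqref{drift}, $s_{j+1}\le s_j+2C_1\kappa r_j^\gamma$ for $j<k$, so that $s_k\le8C_1+1/8$. By (A1), $\|a^k\|_{B^{k+1}}\ge5/2$. By \eqref{values}, $3/2\le|u|\le L$ on a fraction of $B^{k+1}$ greater than $c$. By Lemma \ref{rigidity}, $B^{k+1}$ is rigid, and \eqref{drift} gives $s_{k+1}\ge5/2-1/8>2$. Since $u$ is continuous at $x$, we have $|u|<3/2$ near $x$. Hence the process stops, and we reach $s_{k+1}\in(2,5]$. This proves \eqref{gap}.

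\step{Step 3: Construction of $E$.}
The set
$$
E_0:=\{x\in B_1\sm J_u\,:\,|u(x)|<2,\ \Phi(x)<c\}
$$
is open, and $|u|<1$ on $E_0$ because $\Phi\ge\varphi(|u|)$. A point $x\in(\partial E_0\cap B_1)\sm J_u$ therefore satisfies $|u(x)|\le1$ and $\Phi(x)=c$. By \eqref{gap},
$$
\partial E_0\cap B_1\subseteq J_u\cup D .
$$
By the $5r$-covering lemma, $D$ is contained in an open set $V=\bigcup_iB_{5\rho_i}(x_i)$, with $\rho_i\le1$ and $\sum_i\rho_i^{N-1}\le\mu_u(B_2)/\eta$. In particular $|V|+\hn(\partial^*V)\le C\mu_u(B_2)$.

We set $E:=E_0\sm V$. Let $x\in B_1\sm(J_u\cup\partial^*V)$. If $V$ has density one at $x$, then $E$ has density zero there. If $V$ has density zero at $x$, then $x\notin V$, so $x\notin\partial E_0$ and $E$ has density zero or one at $x$. Thus $\partial^*E\cap B_1\subseteq J_u\cup\partial^*V$. By Federer's criterion $E$ has finite perimeter, and the estimate for its boundary follows.

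Finally, $(B_1\cap\{|u|<1\})\sm E\subseteq J_u\cup V\cup\{\Phi\ge c\}$. The weak type estimate for the maximal function gives $|\{\Phi\ge c\}|\le C\int_{B_2}\varphi(|u|)\,dy\le C\mu_u(B_2)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{separation}]
Assume first that $u$ is regular. For every $q\ge0$, the set of $\lambda>0$ with $q/\lambda\in[1/\Lambda,\Lambda]$ has measure at most $2\log\Lambda$ with respect to $d\lambda/\lambda$. By Fubini's theorem,
$$
\int_{\lambda_1}^{\lambda_2}\mu_{u/\lambda}(B_2)\,\frac{d\lambda}{\lambda}
\le\frac{\lambda_1^{-p}}{p}\int_{B_2}|e(u)|^p\,dx+2\log\Lambda\,\big(|B_2|+2\hn(S^{N-1})\hn(J_u)\big).
$$
We choose $\lambda\in(\lambda_1,\lambda_2)$ at which $\mu_{u/\lambda}(B_2)$ does not exceed its mean value, and we apply Proposition \ref{onelevel} to $u/\lambda$. This gives \eqref{sepineq}.

In general, let $u_k$ be given by Theorem \ref{density} and let $E_k$ be the corresponding sets. Their perimeters are bounded, so along a subsequence $1_{E_k}\to1_E$ and $u_k\to u$ a.e. Then $|u|\le\lambda_2$ a.e.\ on $E$, and the volume term in \eqref{sepineq} is lower semicontinuous by Fatou's lemma. For every compact $\Gamma\subseteq J_u$, the lower semicontinuity of the perimeter in $B_1\sm\Gamma$ gives
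$$
\hn\big((\partial^*E\cap B_1)\sm J_u\big)\le\liminf_{k\to+\infty}\hn\big((\partial^*E_k\cap B_1)\sm J_{u_k}\big)+\hn(J_u\sm\Gamma).
$$
The last term can be made arbitrarily small, and \eqref{sepineq} follows.
\end{proof}

\section{Jump sets and $\sigma$-convergence}\label{sigmasec}

We now show that the $\sigma$-limit contains the jump set of the limit displacement, as well as the boundary of any fragment escaping to infinity. Throughout the section $K_n$ are cracks with $\hn(K_n)\le C$ which $\sigma$-converge to $K$. We begin with a local criterion. If $\Sigma$ is rectifiable, $B_\rho^\pm(x)$ denote the two halves into which the tangent plane to $\Sigma$ at $x$ divides $B_\rho(x)$.

\begin{lemma}\label{criterion}
Let $\Sigma\subseteq\Om'$ be rectifiable, and assume that for $\hn$-a.e.\ $x\in\Sigma$
\begin{equation}\label{local}
\lim_{\rho\to0}\ \limsup_{n\to+\infty}\ \inf_{E\subseteq B_\rho(x)}\Big(\frac{|E\triangle B_\rho^+(x)|}{\rho^N}+\frac{\hs_n^-(E,B_\rho(x))}{\rho^{N-1}}\Big)=0,
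\end{equation}
the infimum being taken over sets of finite perimeter. Then $\Sigma\tsub K$.
\end{lemma}

\begin{proof}
We have to show that $h^-(x,\nu_\Sigma(x))=0$ for $\hn$-a.e.\ $x\in\Sigma$. We may assume that $\Sigma$ is compact and contained in $\partial F$, where $F\subset\subset\Om'$ is open with $C^1$ boundary. Passing to complements in \eqref{local} if necessary, we may take for $B_\rho^+(x)$ the half ball on the side of $F$.

Let $A\subseteq\Om'$ be an open neighborhood of $\Sigma$, and let $0<\eps<1$. By the Vitali--Besicovitch theorem there are finitely many balls $B^i=B_{\rho_i}(x_i)\subset\subset A$, with disjoint closures, such that $\hn(\Sigma\sm\bigcup_iB^i)\le\eps$,
$$
\rho_i^{N-1}\le C\hn(\partial F\cap B^i),\qquad \hn\big(\partial F\cap B^i\sm B_{(1-\eps)\rho_i}(x_i)\big)\le C\eps\rho_i^{N-1},
$$
and such that for $n$ large there are sets $E_n^i$ with
$$
|(E_n^i\triangle F)\cap B^i|\le\eps^2\rho_i^N,\qquad \hs_n^-(E_n^i,B^i)\le\eps\rho_i^{N-1}.
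$$
Here $C$ depends only on $N$. Pasting each $E_n^i$ into $F$ as in \eqref{paste}, we obtain sets $F_n$ with $|F_n\triangle F|\le C\eps^2|\Om'|$ and
$$
\hs_n^-(F_n,A)\le\hn\big((\partial F\cap A)\sm\Sigma\big)+\eps+C\eps\,\hn(\partial F).
$$
A diagonal argument and the $\Gamma$-liminf inequality give
$$
\int_\Sigma h^-(x,\nu_F)\,d\hn\le\hs^-(F,A)\le\hn\big((\partial F\cap A)\sm\Sigma\big).
$$
The conclusion follows by letting $A$ shrink to $\Sigma$.
\end{proof}

\begin{theorem}\label{closure}
Let $u_n\in GSBD^p(\Om')$ satisfy $\|e(u_n)\|_{L^p}\le C$ and $J_{u_n}\tsub K_n\cup S$. Let $P\subseteq\Om'$ have finite perimeter and let $u\in GSBD^p(\Om')$. Assume that $u_n\to u$ in measure on $P$ and that $|u_n|\to+\infty$ in measure on $\Om'\sm P$. Then
$$
(J_u\cap P^{(1)})\cup(\partial^*P\cap\Om')\tsub K\cup S .
$$
In particular, if $u_n\to u$ in measure on $\Om'$, then $J_u\tsub K\cup S$.
\end{theorem}

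\begin{proof}
Passing to a subsequence does not change $K$, so we may assume that the measures $|e(u_n)|^p\,dx+\hn\res J_{u_n}$ converge weakly$^*$ to a finite measure $\mu$. Let $\Sigma$ be the set on the left-hand side with $S$ removed. We check \eqref{local}.

For $\hn$-a.e.\ $x\in\Sigma$ we have $\hn(S\cap B_\rho(x))=o(\rho^{N-1})$, and there is $M$ such that $\mu(\overline B_{2\rho}(x))<M\rho^{N-1}$ for all small $\rho$. Moreover there are $\bar u\in\R^N$ and $\lambda_2>0$ such that, for every $\lambda_1>0$,
\begin{equation}\label{twosides}
\limsup_{n\to+\infty}\Big(|B_\rho^+(x)\cap\{|u_n-\bar u|\ge\lambda_1\}|+|B_\rho^-(x)\cap\{|u_n-\bar u|\le\lambda_2\}|\Big)=o(\rho^N).
\end{equation}
Indeed, if $x\in J_u\cap P^{(1)}$ we take $\bar u:=u^+(x)$ and $\lambda_2:=\frac12|u^+(x)-u^-(x)|$. If $x\in\partial^*P$ we take $B_\rho^+(x)$ on the side of $P$, $\bar u$ equal to the approximate limit of $u$ from that side, and $\lambda_2:=1$.

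Fix $\lambda_1<\lambda_2$ and a small $\rho$. For $n$ large, the function $w_n(y):=u_n(x+\rho y)-\bar u$ on $B_2$ satisfies
$$
\hn(J_{w_n})\le M,\qquad\int_{B_2}|e(w_n)|^p\,dy\le M\rho^{p-1}.
$$
We apply Theorem \ref{separation} to $w_n$ and scale back, obtaining sets $E_n\subseteq B_\rho(x)$. Up to a null set, $E_n\triangle B_\rho^+(x)$ is contained in the union of $(B_\rho(x)\cap\{|u_n-\bar u|<\lambda_1\})\sm E_n$ and of the two sets in \eqref{twosides}. Since $J_{u_n}\tsub K_n\cup S$, we get
$$
\limsup_{n\to+\infty}\Big(\frac{|E_n\triangle B_\rho^+(x)|}{\rho^N}+\frac{\hs_n^-(E_n,B_\rho(x))}{\rho^{N-1}}\Big)
\le\frac{C\,(1+M+\lambda_1^{-p}M\rho^{p-1})}{\log(\lambda_2/\lambda_1)}+o(1)
$$
as $\rho\to0$. Letting first $\rho\to0$ and then $\lambda_1\to0$ we obtain \eqref{local}, and Lemma \ref{criterion} applies.
\end{proof}

\section{A $\Gamma$-convergence result for linearized Griffith energies}\label{gammasec}

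From now on we assume (F) and (G), and $\psi_n\to\psi$ strongly in $W^{1,p}(\Om';\R^N)$. We first consider the bulk energy. For bounded $a_0$ the next statement is essentially contained in \cite[Theorem 2.4(i)]{FPS}. We give a direct proof for our growth conditions, combining Theorem \ref{korn} with Lipschitz truncation \cite{AF} as in \cite{CC2,FPS}.

\begin{proposition}\label{bulklsc}
Let $u_n,u\in GSBD^p(\Om)$ be such that $u_n\to u$ in measure and $\|e(u_n)\|_{L^p}+\hn(J_{u_n})\le C$. Then
$$
\int_\Om f(x,e(u))\,dx\le\liminf_{n\to+\infty}\int_\Om f_n(x,e(u_n))\,dx .
$$
\end{proposition}

\begin{proof}
We may assume that the lower limit is a limit and that $u_n\to u$ a.e. We may also assume that $f_n(x,e(u_n))\,dx$ and $|e(u_n)|^p\,dx+\hn\res J_{u_n}$ converge weakly$^*$ to finite measures $\mu$ and $\mu'$. Let $\phi:=f(\cdot,e(u))$. Let $x$ be a Lebesgue point of $\phi$ and $a_0$ at which $\mu$ and $\mu'$ have finite derivatives with respect to the Lebesgue measure. It suffices to prove that $\frac{d\mu}{dx}(x)\ge\phi(x)$. Below, $k$ is a large integer, $B=B_\rho(x)$ with $\rho$ small depending on $k$, $n$ is large, and $C$ is independent of $k,\rho,n$.

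Theorem \ref{korn} and Korn's inequality give $z_n\in W^{1,p}(B;\R^N)$, sets $\omega_n$ and rigid motions $a_n$ such that $z_n=u_n$ outside $\omega_n$ and
$$
|\omega_n|\le C\rho^{N}\rho^{N/(N-1)},\qquad\int_B|\nabla(z_n-a_n)|^p\,dy\le C\rho^N .
$$
By the maximal function estimate there is $G_n\ge0$, with $\int_BG_n^p\,dy\le C\rho^N$, such that for every $T>0$ the map $z_n-a_n$ is $CT$-Lipschitz on $\{G_n\le T\}$. Since $\sum_{j=1}^k2^{jp}|\{G_n>2^j\}|\le C\rho^N$, we can choose $T_n\in\{2,\dots,2^k\}$ with $T_n^p|\{G_n>T_n\}|\le C\rho^N/k$. For $\rho$ small, the set $Y_n:=\omega_n\cup\{G_n>T_n\}$ then satisfies
$$
|Y_n|\le T_n^p|Y_n|\le C\rho^N/k .
$$
By Lipschitz extension we find $w_n$ such that $w_n=u_n$ on $B\sm Y_n$ and $w_n-a_n$ is $CT_n$-Lipschitz on $B$.

As $(u_n)$ is bounded in measure and $|Y_n|\le|B|/2$, (A3) shows that $(w_n)$ is bounded in $W^{1,\infty}(B;\R^N)$. Along a subsequence $w_n\to w$ uniformly. Moreover $w=u$ a.e.\ outside $Y:=\liminf_nY_n$, and $|Y|\le C\rho^N/k$. By (F) and \eqref{growth},
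$$
\int_{B\sm Y}\phi\,dy\le\int_Bf(y,e(w))\,dy\le\liminf_{n\to+\infty}\int_Bf_n(y,e(w_n))\,dy
\le\mu(\overline B)+\limsup_{n\to+\infty}\int_{Y_n}(a_0+CT_n^p)\,dy .
$$
Since $x$ is a Lebesgue point of $\phi$ and $a_0$, dividing by $|B|$ and letting $\rho\to0$ gives $\phi(x)\le\frac{d\mu}{dx}(x)+C/k$. We conclude by letting $k\to+\infty$.
\end{proof}

The next theorem is the counterpart of \cite[Theorem 6.4]{GP}, with boundary conditions. The scheme of covering the jump set and extending from both sides is that of \cite{FL}. Theorem \ref{korn} takes the place of the reflections used in \cite{FL,FS}.

\begin{theorem}[\bf Transfer of Jump Sets]\label{transfer}
Let $K_n$ be cracks which $\sigma$-converge to $K$, and let $v\in GSBD^p(\Om')$ with $v=\psi$ on $\Om'\sm\Omb$. Then there are $v_n\in GSBD^p(\Om')$, with $v_n=\psi_n$ on $\Om'\sm\Omb$, such that $v_n\to v$ in measure and
\begin{gather}
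\limsup_{n\to+\infty}\int_\Om f_n(x,e(v_n))\,dx\le\int_\Om f(x,e(v))\,dx,\label{trbulk}\\
\limsup_{n\to+\infty}\int_{J_{v_n}\sm(K_n\cup S)}g_n(x,\nu)\,d\hn\le\int_{J_v\sm(K\cup S)}g(x,\nu)\,d\hn.\label{trsurf}
\end{gather}
\end{theorem}

\begin{proof}
Fix $0<\eps<1/2$. By a diagonal argument it is enough to obtain \eqref{trbulk} and \eqref{trsurf} up to errors $C\eps$, together with $\limsup_n|\{|v_n-v|>\eps\}|\le C\eps$. Here and below $C$ does not depend on $\eps$ or $n$.

\step{Step 1: Covering of the jump set.}
For $B=B_r(x)$ and $\nu\in S^{N-1}$, consider the caps
$$
A^\pm:=\{y\in B\,:\,\pm(y-x)\cdot\nu>\eps r\}.
$$
We apply Theorem \ref{korn} on $A^\pm$. We then extend the resulting functions to $B$ by subtracting a rigid motion, using Korn's inequality and a Sobolev extension, and adding the rigid motion back. This gives $z^\pm\in W^{1,p}(B;\R^N)$ and $\omega^\pm\subseteq A^\pm$ such that $z^\pm=v$ on $A^\pm\sm\omega^\pm$ and
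\begin{equation}\label{caps}
\hn(\partial^*\omega^\pm)\le c_\eps\hn(J_v\cap A^\pm),\qquad\int_B|e(z^\pm)|^p\,dy\le c_\eps\int_B|e(v)|^p\,dy,
\end{equation}
where $c_\eps\ge1$ depends only on $\eps,N,p$. Since $|J_v|=0$, there is an open set $U$, with $J_v\subseteq U\subseteq\Om'$, such that
\begin{equation}\label{smallU}
|U|+\int_{U\cap\Om}a_0\,dy+\int_U\big(c_\eps|e(v)|^p+|e(\psi)|^p\big)\,dy\le\eps .
\end{equation}

To $\hn$-a.e.\ $x\in J_v\sm S$ we associate an open set $F$ with $x\in\partial F$. If $x\in\partial\Om$ we take $F:=\Om'\sm\Omb$. If $x\in\Om$ we take $F$ from a fixed countable family of $C^1$ sets whose boundaries cover $\hn$-almost all of $J_v$. Let $\nu:=\nu_F(x)$. Set $\Sigma:=K$ if $x\in K$, and $\Sigma:=J_v\sm(K\cup S)$ otherwise. For $\hn$-a.e.\ such $x$ and all small $r$, the ball $B=B_r(x)$ has the following properties:
\begin{gather}
\overline B\subseteq U,\qquad \overline B\subseteq\Om\ \text{ if }x\in\Om,\qquad A^+\subseteq F,\qquad A^-\cap\overline F=\emptyset,\label{b1}\\
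\hn\big((\partial F\cap B)\sm\Sigma\big)+c_\eps\hn\big((J_v\cap B)\sm\partial F\big)+\int_{\partial F\cap B}|\nu_F-\nu|\,d\hn\le\eps r^{N-1},\label{b2}\\
\hn\big(\partial F\cap B\sm B_{(1-\eps)r}(x)\big)\le C\eps r^{N-1},\qquad r^{N-1}\le C\hn(J_v\cap B).\label{b3}
\end{gather}
By the Vitali--Besicovitch theorem we select finitely many such balls $B^i$, of radii $r_i$ and with disjoint closures, such that $\hn(J_v\cap\partial B^i)=0$ and $\hn(J_v\sm(S\cup\bigcup_iB^i))\le\eps$. By \eqref{b3}, $\sum_ir_i^{N-1}\le C$. In the balls centered on $\partial\Om$ we take $z^+:=\psi$ and $\omega^+:=\emptyset$.

\step{Step 2: The new jump surfaces.}
Let $B=B_r(x)$ be one of the selected balls. We construct sets $E_n$ of finite perimeter which coincide with $F$ near $\partial B$, contain $F\cap B$ if $x\in\partial\Om$, and satisfy
\begin{equation}\label{goodsets}
\limsup_{n\to+\infty}\int_{(\partial^*E_n\cap B)\sm K_n}g_n(y,\nu_{E_n})\,d\hn\le\int_{(J_v\cap B)\sm(K\cup S)}g(y,\nu_v)\,d\hn+C\eps r^{N-1}.
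\end{equation}
If $x\in K$, we start from a recovery sequence $E_n\to F$ for $\hs^-(\cdot,B)$, and \eqref{goodsets} follows from \eqref{hminus} and \eqref{b2}. If $x\notin K$, we start from a recovery sequence $E_n\to F$ for (G) in $B$, and \eqref{goodsets} follows from \eqref{b2}.

If $x\in\partial\Om$, we next replace $E_n$ by $E_n\cup F$. This removes from the boundary the part $\partial^*E_n\cap F$, which does not meet $K_n$ and on which $g_n=\beta+1$. It adds at most the set $\Gamma_n:=\partial F\cap\partial^*(F\sm E_n)\cap B$, on which $g_n\le\beta$. Let $\chi\in C^1_c(B)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{(1-\eps)r}(x)$. We apply the Gauss--Green formula to the field $\chi\nu$ on $F\sm E_n$. Since $|(F\sm E_n)\cap B|\to0$, we get
$$
\int_{\Gamma_n}\chi\,\nu\cdot\nu_F\,d\hn\le\hn(\partial^*E_n\cap F\cap B)+o(1).
$$
By \eqref{b2} and \eqref{b3}, it follows that $\hn(\Gamma_n)\le\hn(\partial^*E_n\cap F\cap B)+C\eps r^{N-1}+o(1)$. So \eqref{goodsets} is preserved.

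Finally we paste $E_n$ with $F$ near $\partial B$. By \eqref{paste} and \eqref{b3} this again preserves \eqref{goodsets}.

\step{Step 3: Covering of the bulk.}
Let $\Om_0:=\Om\sm\bigcup_i\overline{B^i}$. For a.e.\ $x\in\Om_0$, setting $\xi:=e(v)(x)$ and $D:=B_r(x)$, we have
$$
\hn(J_v\cap D)+\int_D\big(|e(v)-\xi|^p+|a_0-a_0(x)|\big)\,dy=o(r^N).
$$
Applying Theorem \ref{korn} to $y\mapsto v(y)-\xi y$ on $D$, we find $z\in W^{1,p}(D;\R^N)$ and $\omega\subseteq D$ such that $z=v$ on $D\sm\omega$ and $\hn(\partial^*\omega)+|\omega|+\int_D|e(z)-\xi|^p\,dy=o(r^N)$. Hence, for $r$ small,
\begin{equation}\label{bulkballs}
\hn(\partial^*\omega)+|\omega|+\int_\omega f(y,e(z))\,dy\le\eps|D| .
\end{equation}
We select finitely many such balls $D^j\subset\subset\Om_0$, with disjoint closures, such that
\begin{equation}\label{rest}
\int_{\Om_0\sm\bigcup_jD^j}\big(a_0+|e(v)|^p\big)\,dy\le\eps .
\end{equation}
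Let $z^j,\omega^j$ be the corresponding functions and sets, and let $z_n^j\in z^j+W_0^{1,p}(D^j;\R^N)$ be recovery sequences for $z^j$ in (F).

\step{Step 4: Conclusion.}
In each $B^i$ we set $\tilde v_n:=z^+$ on $E_n$ and $\tilde v_n:=z^-$ outside $E_n$. In each $D^j$ we set $\tilde v_n:=z_n^j$. Elsewhere we set $\tilde v_n:=v$. By Step 2, $\tilde v_n=\psi$ on $\Om'\sm\Omb$. Let $\zeta\in C_c^\infty(\Om)$ be equal to $1$ on $\bigcup_jD^j$, and define
$$
v_n:=\tilde v_n+(1-\zeta)(\psi_n-\psi).
$$
Then $v_n=\psi_n$ on $\Om'\sm\Omb$. By \eqref{smallU} and \eqref{bulkballs}, $\limsup_n|\{|v_n-v|>\eps\}|\le C\eps$.

By \eqref{bulkballs}, the bulk energy of $v_n$ in $D^j$ converges to a number not exceeding $\int_{D^j}f(y,e(v))\,dy+\eps|D^j|$. In the rest of $\Om$ it is at most $C\eps+o(1)$, by \eqref{growth}, \eqref{caps}, \eqref{smallU} and \eqref{rest}. This gives \eqref{trbulk} up to $C\eps$.

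Up to $\hn$-null sets, $J_{v_n}\sm S$ is contained in the union of the following sets.
\begin{itemize}
\item The sets $\partial^*E_n\cap B^i$, which are estimated by \eqref{goodsets}.
\item The set $J_v\sm(S\cup\bigcup_iB^i)$, of measure at most $\eps$.
\item The parts of the spheres $\partial B^i$ where the inner traces of $\tilde v_n$ and $v$ differ. By \eqref{b1} they lie in $\partial^*\omega^+\cup\partial^*\omega^-$ or in the band between the two caps. By \eqref{caps} and \eqref{b2} their measure is at most $C\eps r_i^{N-1}$.
\item The sets $\partial^*\omega^j\cap\partial D^j$, of total measure at most $\eps|\Om|$.
\end{itemize}
Since $g_n\le\beta+1$ and $\sum_ir_i^{N-1}\le C$, we obtain \eqref{trsurf} up to $C\eps$.
\end{proof}

We can now show that bulk and surface energies do not interact. For $S=\partial\Om$ the next theorem removes the restrictions $N=2$ and $p\ge2$ from \cite[Theorem 2.4(ii)]{FPS}.

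\begin{theorem}\label{gammaresult}
On $GSBD^p(\Om')$ consider the functionals equal to
$$
\int_\Om f_n(x,e(u))\,dx+\int_{J_u\sm S}g_n(x,\nu)\,d\hn
$$
if $u=\psi_n$ on $\Om'\sm\Omb$, and to $+\infty$ otherwise. With respect to convergence in measure, they $\Gamma$-converge to the functional defined in the same way by $f$, $g$ and $\psi$.
\end{theorem}

\begin{proof}
The $\Gamma$-limsup inequality is Theorem \ref{transfer} with $K_n=\emptyset$. For the $\Gamma$-liminf inequality, let $u_n\to u$ in measure. We may assume that the energies converge to a finite limit, and that the cracks $K_n:=J_{u_n}\sm S$ $\sigma$-converge to some $K$. Then $u=\psi$ on $\Om'\sm\Omb$, and $J_u\sm S\tsub K$ by Theorem \ref{closure}. The conclusion follows from Propositions \ref{sigmaprop} and \ref{bulklsc}.
\end{proof}

\section{Stability of unilateral minimizers in linearized elasticity}\label{stabilitysec}

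In view of the time discretization of Section \ref{evolsec}, we allow a small error in the minimality property.

\begin{definition}\label{defmin}
Let $\eps\ge0$, let $K$ be a crack and let $u\in AD(\psi,K)$. The pair $(u,K)$ is an {\it $\eps$-unilateral minimizer} for $f$, $g$ and $\psi$ if
$$
\int_\Om f(x,e(u))\,dx\le\int_\Om f(x,e(v))\,dx+\int_{H\sm K}g(x,\nu)\,d\hn+\eps
$$
for every crack $H$ with $K\tsub H$ and every $v\in AD(\psi,H)$. If $\eps=0$ we call it a {\it unilateral minimizer}.
\end{definition}

The following is our main theorem.

\begin{theorem}\label{stabilitythm}
Let $N\ge2$ and $1<p<+\infty$, and assume \eqref{growth}, {\rm(F)} and {\rm(G)}. Let $\psi_n\to\psi$ strongly in $W^{1,p}(\Om';\R^N)$ and let $\eps_n\to0$. Let $(u_n,K_n)$ be $\eps_n$-unilateral minimizers for $f_n$, $g_n$ and $\psi_n$, such that $\hn(K_n)\le C$ and $K_n$ $\sigma$-converges to $K$.
\begin{itemize}
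\item[(1)] If $u_n\to u$ in measure, then $u\in AD(\psi,K)$ and $(u,K)$ is a unilateral minimizer for $f$, $g$ and $\psi$. Moreover $e(u_n)\weak e(u)$ weakly in $L^p(\Om)$ and
\begin{equation}\label{convbulk}
\lim_{n\to+\infty}\int_\Om f_n(x,e(u_n))\,dx=\int_\Om f(x,e(u))\,dx .
\end{equation}
\item[(2)] In general, along a subsequence there are piecewise rigid motions $a_n\in AD(0,K)$, subordinate to a fixed Caccioppoli partition, such that $u_n-a_n$ converges a.e.\ to a function $u$ for which all the conclusions of {\rm(1)} hold.
\end{itemize}
\end{theorem}

\begin{proof}
Testing minimality with $(\psi_n,K_n)$ and using \eqref{growth}, we see that $(e(u_n))$ is bounded in $L^p$. Also $\hn(J_{u_n})\le C+\hn(S)$. Let $P_j$, $a_n^j$ and $u$ be given by Theorem \ref{compactness} in $\Om'$.

If $u_n$ converges in measure on a subset of $P_j$ of positive measure, then the affine maps $a_n^j$ converge. This can happen for at most one index $j$. Since $u_n=\psi_n$ outside $\Omb$, there is exactly one such index, say $j=0$, and $P_0$ contains almost all of $\Om'\sm\Omb$. Adding $\lim_na_n^0$ to $u$ on $P_0$, we may take $a_n^0=0$, so that $u=\psi$ on $\Om'\sm\Omb$. We set $a_n:=\sum_ja_n^j1_{P_j}$. In case (1) the same remark shows that $P_0=\Om'$ and $a_n=0$. As the argument applies to every subsequence, (1) follows from the proof of (2).

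For each $j$, the sequence $u_n-a_n^j$ converges to $u$ a.e.\ on $P_j$ and diverges a.e.\ outside $P_j$. By Theorem \ref{closure},
$$
(J_u\cap P_j^{(1)})\cup(\partial^*P_j\cap\Om')\tsub K\cup S .
$$
The sets $P_j^{(1)}$ and $\partial^*P_j$ cover $\hn$-almost all of $\Om'$ \cite[Theorem 4.17]{AFP}. Hence $u\in AD(\psi,K)$ and $a_n\in AD(0,K)$.

Let $H$ be a crack with $K\tsub H$, let $v\in AD(\psi,H)$, and let $v_n$ be given by Theorem \ref{transfer}. The pair $(v_n,K_n\cup(J_{v_n}\sm S))$ is a competitor for $(u_n,K_n)$. Applying Proposition \ref{bulklsc} to $u_n-a_n$, which has the same strain as $u_n$, we obtain
\begin{align*}
\int_\Om f(x,e(u))\,dx&\le\liminf_{n\to+\infty}\int_\Om f_n(x,e(u_n))\,dx\le\limsup_{n\to+\infty}\int_\Om f_n(x,e(u_n))\,dx\\
&\le\limsup_{n\to+\infty}\Big(\int_\Om f_n(x,e(v_n))\,dx+\int_{J_{v_n}\sm(K_n\cup S)}g_n(x,\nu)\,d\hn+\eps_n\Big)\\
&\le\int_\Om f(x,e(v))\,dx+\int_{H\sm K}g(x,\nu)\,d\hn .
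\end{align*}
Thus $(u,K)$ is a unilateral minimizer. The choice $(v,H)=(u,K)$ gives \eqref{convbulk}.
\end{proof}

\begin{remark}[\bf energies depending on the full gradient]
The proof of part (1) also covers maps $u\in GSBV^p(\Om';\R^m)$, with $\nabla u$ in place of $e(u)$ and constants in place of rigid motions. For $m=1$ this is the case treated in \cite[Theorems 6.2 and 7.3]{GP}. Three changes are needed. Ambrosio's compactness theorem \cite[Theorem 4.36]{AFP} replaces Theorem \ref{compactness}. Theorem \ref{closure} is applied to the fields $(u_n^i,0,\dots,0)\in GSBD^p(\Om')$, $i=1,\dots,m$. Theorem \ref{korn} is applied to the same fields: we use it only when $|\omega|\le|A|/2$, and then Korn's inequality and the identity $z=(u^i,0,\dots,0)$ outside $\omega$ give $\|\nabla z\|_{L^p(A)}\le C\|\nabla u^i\|_{L^p(A)}$.
\end{remark}

\section{Quasistatic crack growth in linearly elastic composites}\label{evolsec}

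In this section $p=2$ and $f_n(x,\xi)=\C_n(x)\xi:\xi$, where the elasticity tensors $\C_n$ are symmetric and satisfy $\alpha|\xi|^2\le f_n(x,\xi)\le\beta|\xi|^2$. Since $\Gamma$-limits of nonnegative quadratic forms are quadratic \cite[Theorem 11.10]{dm}, we have $f(x,\xi)=\C(x)\xi:\xi$, with the same bounds. We write
$$
Q(v,w):=\int_\Om\C e(v):e(w)\,dx,\qquad Q(v):=Q(v,v),\qquad\Es(u,K):=Q(u)+\int_Kg(x,\nu)\,d\hn,
$$
and we define $Q_n$ and $\Es_n$ in the same way. The boundary datum is a map $\psi\in W^{1,1}(0,T;H^1(\Om';\R^N))$.

\begin{definition}\label{defevol}
A {\it quasistatic evolution} for $f$, $g$ and $\psi$ is a map $t\mapsto(u(t),K(t))$, with $K(t)$ a crack, $u(t)\in AD(\psi(t),K(t))$ and $t\mapsto e(u(t))\in L^2$ measurable, which has the following properties.
\begin{itemize}
\item[(1)] {\it Irreversibility:} $K(s)\tsub K(t)$ for $s\le t$.
\item[(2)] {\it Static equilibrium:} $(u(t),K(t))$ is a unilateral minimizer for every $t$, and $(u(0),K(0))$ minimizes $\Es(v,H)$ among all cracks $H$ and all $v\in AD(\psi(0),H)$.
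\item[(3)] {\it Energy balance:} for every $t\in[0,T]$,
$$
\Es(u(t),K(t))=\Es(u(0),K(0))+2\int_0^tQ(u(\tau),\dot\psi(\tau))\,d\tau .
$$
\end{itemize}
\end{definition}

To treat existence and homogenization together, we call $(u_n(t),K_n(t))$ a sequence of {\it approximate evolutions} if $t\mapsto e(u_n(t))$ is measurable and there are $\eps_n\to0$ and data $\psi_n(t)\to\psi(t)$ in $H^1$, uniformly in $t$, such that:
\begin{itemize}
\item[(a)] $K_n(s)\tsub K_n(t)$ for $s\le t$;
\item[(b)] $(u_n(t),K_n(t))$ is an $\eps_n$-unilateral minimizer for $f_n$, $g_n$ and $\psi_n(t)$, and at $t=0$ it minimizes $\Es_n$ up to $\eps_n$ among all admissible pairs;
\item[(c)] for every $t$, with $\vartheta_n(\tau):=2Q_n(u_n(\tau),\dot\psi(\tau))$,
$$
\Es_n(u_n(t),K_n(t))\le\Es_n(u_n(0),K_n(0))+\int_0^t\vartheta_n(\tau)\,d\tau+\eps_n .
$$
\end{itemize}
Condition (b) alone gives $Q_n(u_n(t))\le Q_n(\psi_n(t))+\eps_n\le C$. It follows that quasistatic evolutions for $f_n$, $g_n$ and $\psi_n$, with $\psi_n\to\psi$ in $W^{1,1}(0,T;H^1)$, are approximate evolutions.

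Approximate evolutions always exist. Let $t_i:=iT/n$ and $K^{-1}:=\emptyset$. Choose $(u^i,K^i)$ minimizing $\Es_n$ up to $n^{-2}$ among the pairs $(v,H)$ with $K^{i-1}\tsub H$ and $v\in AD(\psi(t_i),H)$. For $t\in[t_i,t_{i+1})$ set $(u_n(t),K_n(t),\psi_n(t)):=(u^i,K^i,\psi(t_i))$. Then (a) and (b) hold. With $\delta_i:=\psi(t_i)-\psi(t_{i-1})$, comparison with $(u^{i-1}+\delta_i,K^{i-1})$ gives
$$
\Es_n(u^i,K^i)\le\Es_n(u^{i-1},K^{i-1})+\int_{t_{i-1}}^{t_i}\vartheta_n(\tau)\,d\tau+Q_n(\delta_i)+n^{-2}.
$$
Summing over $i$ we get (c), because $\sum_i\|\delta_i\|^2_{H^1}\to0$ and $\max_i\int_{t_{i-1}}^{t_i}|\vartheta_n|\,d\tau\to0$.

Given Theorem \ref{stabilitythm}, the proof of the next result follows the scheme of \cite{DMFT} and \cite[Theorem 8.1]{GP}.

\begin{theorem}\label{compevol}
Let $(u_n(t),K_n(t))$ be approximate evolutions. There are a subsequence, independent of $t$, and a quasistatic evolution $(u(t),K(t))$ for $f$, $g$ and $\psi$ such that, for every $t\in[0,T]$, $K_n(t)$ $\sigma$-converges to $K(t)$, $e(u_n(t))\weak e(u(t))$ weakly in $L^2(\Om)$, and
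$$
Q_n(u_n(t))\to Q(u(t)),\qquad\int_{K_n(t)}g_n(x,\nu)\,d\hn\to\int_{K(t)}g(x,\nu)\,d\hn .
$$
\end{theorem}

\begin{proof}
By (b) and (c), both $Q_n(u_n(t))$ and $\ell_n(t):=\hn(K_n(t))$ are bounded uniformly in $n$ and $t$.

\step{Step 1: The limit cracks.}
By Helly's theorem we may assume that $\ell_n\to\ell$ pointwise. Let $I\subseteq[0,T]$ be a countable dense set containing the discontinuity points of $\ell$. By Proposition \ref{sigmaprop} we may assume that $K_n(s)$ $\sigma$-converges for all $s\in I$.

The functionals $\hs_n^-$ associated with $K_n(s)$ and $K_n(t)$ differ by at most $|\ell_n(t)-\ell_n(s)|$. Hence, for $t\notin I$, the upper and lower $\Gamma$-limits at time $t$ differ by at most $2|\ell(t)-\ell(s)|$ for every $s\in I$, and so they coincide. By Proposition \ref{sigmaprop}, $K_n(t)$ then $\sigma$-converges to a crack $K(t)$ for every $t$. The $\Gamma$-limits decrease with $t$, so for $s\le t$ the density $h^-$ at time $t$ vanishes on $K(s)$. Therefore $K(s)\tsub K(t)$.

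\step{Step 2: The limit displacements.}
Fix $t$. By Theorem \ref{stabilitythm}, every subsequence has a further subsequence along which $u_n(t)-a_n$ converges to some $u(t)$ such that $(u(t),K(t))$ is a unilateral minimizer. In particular $u(t)$ minimizes $Q$ on the affine space $AD(\psi(t),K(t))$, so $e(u(t))$ is uniquely determined. We fix one such $u(t)$. Then $e(u_n(t))\weak e(u(t))$ and $Q_n(u_n(t))\to Q(u(t))$ along the whole sequence.

Let $w\in H^1(\Om;\R^N)$ and $s\in\R$. We apply Proposition \ref{bulklsc} to $u_n(t)-a_n+sw$ along the subsequences above, and expand the squares. This gives
$$
2sQ(u(t),w)\le\liminf_{n\to+\infty}2sQ_n(u_n(t),w)+\beta s^2\|e(w)\|_{L^2}^2 .
$$
Dividing by $|s|$ and letting $s\to0^\pm$, we get $Q_n(u_n(t),w)\to Q(u(t),w)$. Hence $\vartheta_n\to\vartheta:=2Q(u,\dot\psi)$ a.e., and in $L^1(0,T)$ by dominated convergence.

Write $E_n(t):=\Es_n(u_n(t),K_n(t))$ and $E(t):=\Es(u(t),K(t))$. By Proposition \ref{sigmaprop},
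\begin{equation}\label{lsctot}
E(t)\le\liminf_{n\to+\infty}E_n(t).
\end{equation}
By (b) and Theorem \ref{gammaresult}, $\limsup_nE_n(0)\le\Es(v,H)$ for every crack $H$ and every $v\in AD(\psi(0),H)$. Thus $(u(0),K(0))$ is a global minimizer and $E_n(0)\to E(0)$.

\step{Step 3: Continuity of the strain.}
Let $s<t$ and $\delta:=\psi(t)-\psi(s)$. The function $w:=\frac12(u(s)+u(t)-\delta)$ belongs to $AD(\psi(s),K(t))$. Minimality at times $s$ and $t$ gives
$$
Q(u(s))\le Q(w)+(\beta+1)\hn(K(t)\sm K(s)),\qquad Q(u(t))\le Q(w+\delta).
$$
Adding these inequalities and using the parallelogram identity, we find
$$
\|e(u(t))-e(u(s))\|_{L^2(\Om)}^2\le C\big(\|\delta\|_{H^1}+\hn(K(t)\sm K(s))\big).
$$
Since $t\mapsto\hn(K(t))$ is monotone, $t\mapsto e(u(t))$ is continuous outside a countable set. In particular it is measurable.

\step{Step 4: Energy balance.}
With $s,t,\delta$ as above, minimality at time $s$ gives
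$$
E(s)\le\Es(u(t)-\delta,K(t))=E(t)-2\int_s^tQ(u(t),\dot\psi(\tau))\,d\tau+Q(\delta).
$$
We sum this inequality over a partition of $[0,t]$ and let the mesh tend to zero. By Step 3 and dominated convergence, $E(t)\ge E(0)+\int_0^t\vartheta\,d\tau$. Together with \eqref{lsctot} and (c), this yields
$$
E(t)\le\liminf_{n\to+\infty}E_n(t)\le\limsup_{n\to+\infty}E_n(t)\le E(0)+\int_0^t\vartheta(\tau)\,d\tau\le E(t).
$$
So the energy balance holds and the total energies converge. Since the bulk energies converge by Step 2, so do the surface energies.
\end{proof}

For a constant sequence of densities we obtain the following existence result. For $N=2$, constant $\C$ and $g\equiv1$ it is due to Friedrich and Solombrino \cite{FS}.

\begin{corollary}\label{existence}
Let $N\ge2$. Let $f(x,\xi)=\C(x)\xi:\xi$, with $\C$ measurable and symmetric and $\alpha|\xi|^2\le f(x,\xi)\le\beta|\xi|^2$. Let $g$ be continuous on $\Omb\times S^{N-1}$, with $\alpha\le g\le\beta$, and assume that each $g(x,\cdot)$ is the restriction of a norm. Then for every $\psi\in W^{1,1}(0,T;H^1(\Om';\R^N))$ there exists a quasistatic evolution for $f$, $g$ and $\psi$.
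\end{corollary}

\begin{proof}
Take $f_n:=f$ and $g_n:=g$. The bulk functional is convex and continuous on $H^1$, and hence lower semicontinuous in $L^2$, so (F) holds with the same $f$. The extension of $g$ by $\beta+1$ is lower semicontinuous, and its $1$-homogeneous extension in $\nu$ is convex. By Reshetnyak's theorem \cite[Theorem 2.38]{AFP}, (G) holds with the same $g$. It remains to apply Theorem \ref{compevol} to the discrete approximate evolutions constructed above.
\end{proof}

\begin{remark}
Let $f_n(x,\xi)=f_0(nx,\xi)$ and $g_n(x,\nu)=g_0(nx,\nu)$, with $f_0$ and $g_0$ periodic in $x$. Inside $\Om$, the densities in (F) and (G) are then the homogenized elastic energy of the uncracked composite and the homogenized density of the minimal partition problem for $g_0$. Theorem \ref{compevol} thus shows that the effective toughness of a three-dimensional linearly elastic composite, in the globally minimizing model of \cite{FM}, does not depend on its elastic moduli.
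\end{remark}

\end{document}
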